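\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{propa}{Proposition}
\swapnumbers
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{subsec}[thm]{}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newenvironment{mysubsection}[1]{\begin{subsec}\textbf{#1.}}{\end{subsec}}
\newenvironment{myeq}{\stepcounter{thm}\begin{equation}\tag{\thethm}}{\end{equation}}
\newcommand{\A}{\mathcal A}
\newcommand{\C}{\mathcal C}
\newcommand{\D}{\mathcal D}
\newcommand{\I}{\mathcal I}
\newcommand{\V}{\mathcal V}
\newcommand{\Ln}{\mathcal L_{n}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Fp}{{\mathbb F}_{p}}
\newcommand{\BP}{\mathit{BP}}
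\newcommand{\ho}{\operatorname{ho}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\map}{\operatorname{map}}
\newcommand{\THH}{\operatorname{THH}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\op}{^{\operatorname{op}}}
\newcommand{\sh}{^{\sharp}}

\begin{document}
\title{Track categories and rigidity in chromatic homotopy theory}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary: 55P42; \ secondary: 55U35, 55N22, 55S45, 18G80}
\keywords{Track categories, rigidity, $E(n)$-local spectra, $k$-invariants,
topological Hochschild cohomology}

\begin{abstract}
We show that the $2$-primary $E(n)$-local stable homotopy category is rigid at
every height $n$: any stable homotopy theory with the same track category, or
merely the same triangulated homotopy category, is equivalent to that of
$E(n)$-local spectra. At an odd prime $p$ we prove the same for $n\geq 2p$, and for
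$n\geq 2\sqrt p+3$ if $p\geq 19$. Since exotic models exist when $n^{2}+n<2p-2$,
the height at which rigidity sets in has order $\sqrt p$.
\end{abstract}

\maketitle

\section*{Introduction}

A homotopy theory can be recorded as a simplicially enriched category $\C$ (see
\cite{DK}), and so it has a tower of Postnikov sections $P^{k}\C$, formed one
mapping space at a time. The lowest sections are algebraic: $P^{0}\C$ is the
homotopy category, $P^{1}\C$ is the track category, and Blanc and Paoli showed in
\cite{BlP} that $P^{2}\C$ is a two-track category, classified over $P^{1}\C$ by a
cohomology class of Baues-Wirsching type. The purpose of such descriptions is to
learn about $\C$ itself. One would therefore like to know when a low section
determines all of $\C$.

For stable homotopy theories this leads to the \emph{rigidity problem}. The track
category of $\C$ determines the triangulation of $\ho\C$, and one calls $\ho\C$
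\emph{rigid} if the triangulated category determines $\C$. Schwede proved that the
stable homotopy category is rigid, first at the prime $2$ in \cite{Sc1} and then
in general in \cite{Sc2}, building on his work with Shipley in \cite{SS}.

The next examples to consider are the chromatic localizations: the categories
$\Ln$ of $E(n)$-local spectra at a prime $p$. Here the answer depends on $n$ and
$p$. Roitzheim showed in \cite{Ro} that $\ho\mathcal L_{1}$ is rigid for $p=2$ (see
\cite{Is} for the $K(1)$-local analogue). In the other direction, Franke, following
Bousfield \cite{Bo}, proposed in \cite{Fr} an algebraic model for $\ho\Ln$ when
$n^{2}+n<2p-2$. After partial results in \cite{Pa,Ps1}, this was established by
Patchkoria and Pstr\c{a}gowski in \cite{PP}: in that range $\Ln$ has the same
Postnikov section $P^{2p-3-n^{2}-n}$ as a differential graded category, so
$\ho\Ln$ is not rigid. To our knowledge, $(n,p)=(1,2)$ has been the only case of
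positive height in which $\ho\Ln$ was known to be rigid.

\begin{mysubsection}{The case of higher heights}
In this paper we solve the problem at the prime $2$. At each odd prime we solve it
for all but finitely many heights.
\end{mysubsection}

\begin{thma}
Let $n\geq 2$, and suppose that one of the following holds:
\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
\item $p=2$;
\item $n\geq 2p$;
\item $p\geq 19$ and $n\geq 2\sqrt p+3$.
\end{enumerate}
If $\C$ is a presentable stable $\infty$-category and $\ho\C$ is equivalent to
$\ho\Ln$ as a triangulated category, then $\C\simeq\Ln$. This holds in particular
if $\C$ and $\Ln$ have equivalent track categories.
\end{thma}

Thus at large primes there are exotic models up to height about $\sqrt{2p}$, and
none beyond height about $2\sqrt p$. We do not decide rigidity for the heights
left open by \cite{PP} and Theorem A. However, a fixed Postnikov section always
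suffices:

\begin{thmb}
Let $n\geq2$, and let $p$ be any prime. If $\C$ is a presentable stable
$\infty$-category with $P^{2p-3}\C\simeq P^{2p-3}\Ln$, then $\C\simeq\Ln$.
\end{thmb}

Schwede's argument is an induction on the stem, and Roitzheim's uses a full
description of $\pi_{*}L_{1}S$. Neither is available here, since $\pi_{*}L_{n}S$ is
unbounded below and in general unknown. Our proof has two steps:
\begin{enumerate}
\renewcommand{\labelenumi}{(\alph{enumi})}
\item We show that $\C\simeq\Ln$ as soon as the action of
$\alpha_{1}\in\pi_{2p-3}S$ on the generator of $\C$ has nonzero $e$-invariant.
Criteria of this kind appear in \cite{SS} for spectra and in \cite{Ro} for $n=1$.
The new point is that for $n\geq2$, the formal groups of height greater than $n$ have
codimension at least three. This lets us extract from $\C$ an exact endofunctor
of the category of vector bundles on the \emph{whole} moduli stack of formal groups.
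A counting argument shows that it is an equivalence.
\item We show that the triangulation sees the action of $\alpha_{1}$. For $p=2$ we
use the Moore spectrum, as in \cite{Sc1}. For odd $p$ we study the first $k$-invariant
of the category of injective objects of $\C$. Its value on a comodule $M$ depends only
on the triangulation. If $pM=0$, one component of this value is the product of
$\alpha_{1}$ with the $(p-1)$-st power of the obstruction to lifting $M$ modulo
$p^{2}$. We then find comodules for which this product is nonzero.
\end{enumerate}

\begin{mysubsection}{Notation and conventions}
We fix a prime $p$ and a height $n\geq2$, and set $q:=2p-2$. All spectra are
$p$-local, $S$ is the sphere, and $\otimes$ is the smash product. We write
$\alpha_{1}$ for a generator of $\pi_{q-1}S\cong\Z/p$ (so $\alpha_{1}=\eta$ if
$p=2$), and $C\alpha_{1}=S\cup e^{q}$ for its cofiber. An \emph{even finite spectrum}
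has finitely many cells, all of even dimension.

We abbreviate the Johnson-Wilson spectrum $E(n)$ to $E$, and $\BP_{*}\BP$ to
$\Gamma$. As usual $I_{k}=(p,v_{1},\dotsc,v_{k-1})$. Comodules are graded, $\Sigma^{t}$
shifts their grading, and maps have degree zero. For a comodule $M$ over $\Gamma$
we write $\Ext^{s,t}(M):=\Ext^{s}(\Sigma^{t}\BP_{*},M)$, and similarly over $E_{*}E$.
The kernel of $p$ on $M$ is ${}_{p}M$.

We use $\infty$-categories as in \cite{Lu}. Tensor products over ring spectra are
derived, and $[k]$ denotes the $k$-fold suspension of a module spectrum. Ordinary
rings and modules are identified with their Eilenberg-Mac~Lane spectra.
\end{mysubsection}

\begin{mysubsection}{Organization}
Section \ref{ccom} collects what we need about comodules and $E$-local spectra.
Section \ref{cmod} defines models of $\ho\Ln$, and what it means for a model to
\emph{detect $\alpha_{1}$} (Definition \ref{ddetect}). In Section \ref{crec} we show
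that such a model is equivalent to $\Ln$ (Theorem \ref{trec}), which gives Theorem B
and Theorem A(i).

Section \ref{ckinv} studies the first $k$-invariant of a model (Propositions
\ref{pkappa} and \ref{pformula}), and Section \ref{codd} uses it to complete the
proof of Theorem A. Two calculations are deferred to the appendices.
\end{mysubsection}

\section{Comodules and $E(n)$-local spectra}\label{ccom}

We begin with some known facts, and one consequence of the assumption $n\geq 2$.

\begin{mysubsection}{Localization of comodules}\label{sloc}
Let $\Lambda:=E_{*}\otimes_{\BP_{*}}(-)$. By \cite{HS2}, this exact functor identifies
the category of $E_{*}E$-comodules with the quotient of the category of
$\Gamma$-comodules by the localizing subcategory generated by the shifts of
$\BP_{*}/I_{n+1}$.

The associated localization functor on $\Gamma$-comodules has right derived functors
$L^{i}$, and there is a spectral sequence
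$\Ext^{s,*}(L^{i}M)\Rightarrow\Ext^{s+i,*}(\Lambda M)$. If $M=\BP_{*}/I_{k}$ with $k<n$,
then $L^{0}M=M$, and $L^{i}M=0$ for $i\neq 0,n-k$ (see \cite{HS3}). Using the five
lemma, we deduce:
\end{mysubsection}

\begin{lemma}\label{lext}
If $k<n$ and $M$ has a finite filtration whose quotients are shifts of
$\BP_{*}/I_{k}$, then $\Ext^{s,*}(M)\to\Ext^{s,*}(\Lambda M)$ is bijective for
$s<n-k$ and injective for $s=n-k$.
\end{lemma}

Recall also that $\Ext^{0,*}(\BP_{*})=\Z_{(p)}$, that
$\Ext^{0,*}(\BP_{*}/I_{k})=\Fp[v_{k}]$ for $k\geq1$, and that $\Ext^{1,t}(\BP_{*})$ is a
finite $p$-group, which is zero for $t\leq 0$. The group
$\Ext^{1,q}(\BP_{*})\cong\Z/p$ is generated by the extension $\BP_{*}C\alpha_{1}$,
or by the cocycle $t_{1}$ (see \cite[\S\S 4.3, 5.2]{Ra1}).

\begin{defn}
Let $\V$ be the exact category of $\Gamma$-comodules which are concentrated in even
degrees, and are finitely generated and free over $\BP_{*}$. The \emph{type} of
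$M\in\V$ is the list of degrees of a basis, with multiplicities.
\end{def n}

A basis element of lowest degree is primitive. Thus $M$ has a finite filtration with
quotients $\Sigma^{d}\BP_{*}$, where $d$ runs through its type. In particular, all
$\Ext^{1}$ groups in $\V$ are finite, and there are only finitely many isomorphism
classes of each type.

\begin{prop}\label{phartogs}
The functor $\Lambda$ is an equivalence of exact categories from $\V$ to the
category of $E_{*}E$-comodules having a finite filtration by even shifts of $E_{*}$.
\end{prop}

\begin{proof}
For $M,M'\in\V$ we have $\Ext^{s}(M,M')=\Ext^{s,0}(M^{\vee}\otimes M')$, and likewise
over $E_{*}E$. Since $n\geq2$, Lemma \ref{lext} shows that $\Lambda$ is bijective on
$\Hom$ and $\Ext^{1}$ between objects of $\V$. So it is fully faithful, it reflects
exactness, and its essential image is closed under extensions.
\end{proof}

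\begin{mysubsection}{$E$-local spectra}\label{slocal}
We shall use the following four facts.
\begin{enumerate}
\renewcommand{\labelenumi}{(\alph{enumi})}
\item $L_{n}$ is smashing, so $\Ln$ is the category of $L_{n}S$-modules
\cite[Chapter 8]{Ra2}.
\item Each injective comodule $I$ is the $E$-homology of an $E$-local spectrum
$\tilde I$ with $[Y,\tilde I]=\Hom(E_{*}Y,I)$ for all $Y$. Indeed, $I$ is a retract of
$E_{*}E\otimes_{E_{*}}J$ for an injective $E_{*}$-module $J$, and we can use the
corresponding retract of the spectrum representing $\Hom_{E_{*}}(E_{*}(-),J)$.
\item There is an $m$ such that any composite of $m$ maps in $\Ln$, each zero on
$E_{*}$, is null. For maps which become null after smashing with $E$, this is the
Hopkins-Ravenel theorem that $L_{n}S$ is $E$-nilpotent (see \cite[\S 5]{HS1}). The
general case follows because $E_{*}$ has finite global dimension. In particular, the
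Adams spectral sequence $\Ext^{s,t}(E_{*}Y)\Rightarrow\pi_{t-s}Y$ converges for every
$Y\in\Ln$.
\item Call $W$ \emph{evenly generated} if every map to $W$ from a finite spectrum
factors through an even finite spectrum. The even finite spectra over $W$ then form a
filtered category, and the value on $W$ of any homology theory is the colimit of its
values on them. Evenly graded Landweber exact spectra, such as $E^{\otimes k}$ for
$k\geq1$, are evenly generated \cite[\S 2]{HS1}. So are their retracts.
\end{enumerate}
\end{mysubsection}

\section{Track categories and models}\label{cmod}

We first explain how Postnikov sections are related to triangulations. The first part of
the following lemma is standard (compare \cite{BM}).

\begin{lemma}\label{ltrack}
Let $\C$ and $\D$ be stable $\infty$-categories, and let $\Phi:P^{k}\D\to P^{k}\C$ be an
equivalence, with $k\geq1$. Then $\ho\Phi$ is a triangulated equivalence. If
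$k\geq q-1$, it takes $\alpha_{1}\otimes Y$ to $\pm\alpha_{1}\otimes\Phi Y$ for
every object $Y$.
\end{lemma}

\begin{proof}
Given $f:Y\to Y'$, let $F(Z)$ be the fiber of $\map(Y',Z)\to\map(Y,Z)$. The sequence
$$
\pi_{1}\map(Y,Z)\to\pi_{0}F(Z)\to[Y',Z]\to[Y,Z]
$$
of functors of $Z$ is unchanged if we apply $P^{1}$ to the two mapping spaces. It is
corepresented by the triangle $Y\to Y'\to Cf\to\Sigma Y$. By the Yoneda lemma,
$\ho\Phi$ commutes with $\Sigma$ and preserves triangles.

Composition with the tautological loop in $\map(Y,\Sigma Y)$ induces the isomorphisms
$\pi_{j-1}\map(\Sigma Y,Z)\cong\pi_{j}\map(Y,Z)$, so $\Phi$ respects these for
$j\leq k$. Moreover, the infinite loop structure on the mapping spaces of $P^{k}\D$ is
defined by direct sums, so $\Phi$ preserves it. The last claim follows, since
$\alpha_{1}\otimes Y$ is $\alpha_{1}\cdot\Id_{Y}\in\pi_{q-1}\map(Y,Y)$.
\end{proof}

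\begin{defn}
A \emph{model} is a presentable stable $\infty$-category $\C$ with a triangulated
equivalence $\Phi:\ho\Ln\to\ho\C$. We set $X:=\Phi(L_{n}S)$, and let $R$ be the
endomorphism ring spectrum of $X$. The model is \emph{standard} if the unit $S\to R$ is
an $E$-localization.
\end{defn}

Since $X$ is a compact generator, $\C$ is the category of $R$-modules
\cite[Theorem 7.1.2.1]{Lu}. Hence a standard model is equivalent to $\Ln$.

\begin{mysubsection}{The homology theory of a model}\label{shom}
Any model is tensored over spectra. For a spectrum $Y$ we set
$$
G(Y):=\Phi^{-1}(Y\otimes X)\qquad\text{and}\qquad h(Y):=E_{*}G(Y).
$$
Then $G$ is an exact functor of homotopy categories which preserves sums, and
$G(S)=L_{n}S$. We have $\pi_{*}G(Y)=\pi_{*}(Y\otimes R)$, and the unit of $R$ induces the
map $\pi_{*}Y\to\pi_{*}G(Y)$ given by $x\mapsto G(x)$.

The functor $h$ is a homology theory with values in $E_{*}E$-comodules, and
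$h(S)=E_{*}$. If $Y$ is bounded below and has only even cells, $h(Y)$ is concentrated
in even degrees. So $h$ takes a cofiber sequence of three such spectra to a short
exact sequence.
\end{mysubsection}

\begin{defn}\label{ddetect}
A model \emph{detects $\alpha_{1}$} if the extension
\begin{myeq}\label{eqalpha}
0\to E_{*}\to h(C\alpha_{1})\to\Sigma^{q}E_{*}\to0
\end{myeq}
does not split. Equivalently, $G(\alpha_{1})\in\pi_{q-1}L_{n}S$ has nonzero
$e$-invariant in $\Ext^{1,q}(E_{*})\cong\Z/p$.
\end{defn}

\begin{prop}\label{ptwo}
If $p=2$, every model detects $\alpha_{1}$.
\end{prop}

\begin{proof}
Consider the triangle $S\xrightarrow{2}S\xrightarrow{i}S/2\xrightarrow{j}\Sigma S$, and
recall that $2\cdot\Id_{S/2}=i\eta j$. Both $G$ and $L_{n}$ take it to a triangle on
$2:L_{n}S\to L_{n}S$, and we may identify these two triangles. It follows that
$i\,(G\eta-\eta)\,j=0$ in $\ho\Ln$.

Hence $i\,(G\eta-\eta)=2y=i\eta jy$ for some $y\in\pi_{1}(L_{n}S/2)$, so
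$G\eta-\eta-\eta\cdot jy$ is divisible by $2$. The element $jy\in\pi_{0}L_{n}S$ is
killed by $2$, and is therefore zero on $E_{*}$. Thus $\eta\cdot jy$ has trivial
$e$-invariant, and $G\eta$ has the same $e$-invariant as $\eta$.
\end{proof}

\section{Models which detect $\alpha_{1}$}\label{crec}

We now show that a model which detects $\alpha_{1}$ is standard. The main step is a
rigidity statement for the category $\V$.

\begin{defn}
An additive exact functor $T:\V\to\V$ is \emph{normalized} if it is equipped with
isomorphisms $T\Sigma^{2}\cong\Sigma^{2}T$ and $T(\BP_{*})\cong\BP_{*}$.
\end{defn}

\begin{prop}\label{palg}
If a normalized functor $T$ is nonzero on $\Ext^{1,q}(\BP_{*})$, it is an equivalence
of exact categories.
\end{prop}

\begin{proof}
\textbf{Step I.}\ We show that $T$ is injective on each $\Ext^{1,t}(\BP_{*})$.
Let $K$ be the cone of $p:\BP_{*}\to\BP_{*}$ in the bounded derived category of $\V$.
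For $t\neq0$, the long exact sequences identify $\Hom(\Sigma^{t}K,K)$ with
${}_{p}\Ext^{1,t}(\BP_{*})$, while $\Hom(K,K)=\Fp$. The same calculation holds in the
derived category of all comodules, where $K\simeq\BP_{*}/p$. Therefore
$$
\bigoplus_{t}\Hom(\Sigma^{t}K,K)\cong\Fp[v_{1}]
$$
as graded rings. The functor $T$ induces an endomorphism of this ring, and
$T(v_{1})\neq0$ by assumption. So $T$ is injective on ${}_{p}\Ext^{1,t}(\BP_{*})$, and
thus on the finite $p$-group $\Ext^{1,t}(\BP_{*})$.

\textbf{Step II.}\ Call a pair $(M,M')$ \emph{good} if $T$ is bijective on
$\Hom(M,M')$ and injective on $\Ext^{1}(M,M')$. Pairs of shifts of $\BP_{*}$ are good,
by Step I. The five lemma shows that goodness is closed under extensions in each
variable. Hence all pairs are good, and $T$ is fully faithful.

\textbf{Step III.}\ The functor $T$ preserves types, and it is injective on isomorphism
classes. It therefore permutes the finite set of isomorphism classes of each type, so it
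is essentially surjective. Given $M$ and $M'$, some power of $T$ fixes both
isomorphism classes. The injections of finite groups
$$
\Ext^{1}(M,M')\to\Ext^{1}(TM,TM')\to\Ext^{1}(T^{2}M,T^{2}M')\to\dotsb
$$
must then be bijections. Thus the inverse of $T$ is also exact.
\end{proof}

\begin{cor}\label{cdescend}
For $T$ as in Proposition \ref{palg}, there is an autoequivalence $\bar T$ of the
category of evenly graded $E_{*}E$-comodules with $\bar T\Lambda\cong\Lambda T$ on $\V$.
\end{cor}

\begin{proof}
The category of evenly graded $\Gamma$-comodules is equivalent to that of additive left
exact functors from $\V\op$ to abelian groups (see \cite[\S 3.1]{Ps2}). So $T$ extends to
an autoequivalence of it, which commutes with $\Sigma^{2}$.

Clearly $T(\BP_{*}/I_{1})\cong\BP_{*}/I_{1}$. If $T(\BP_{*}/I_{k})\cong\BP_{*}/I_{k}$,
then $T$ induces an automorphism of the graded endomorphism ring $\Fp[v_{k}]$. This
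takes $v_{k}$ to a unit multiple of itself, so
$T(\BP_{*}/I_{k+1})\cong\BP_{*}/I_{k+1}$. Thus $T$ and its inverse preserve the kernel of
$\Lambda$, and descend to the quotient category of \S\ref{sloc}.
\end{proof}

Not every object of $\V$ is the $\BP$-homology of a spectrum. Nevertheless, a model
acts on all of $\V$:

\begin{prop}\label{pfunctor}
For every model there is a normalized functor $T$ with an isomorphism
$\Lambda T(\BP_{*}Y)\cong h(Y)$, natural in the even finite spectrum $Y$.
\end{prop}

\begin{proof}
Let $U$ be the cofiber of $S\to\BP$. Each $M\in\V$ has a cobar resolution, whose $k$-th
term is
$$
\Gamma\otimes_{\BP_{*}}(\BP_{*}U)^{\otimes k}\otimes_{\BP_{*}}M.
$$
This is a sum of even shifts of $\Gamma$. Since $\BP_{*}(-)$ is fully faithful on the
homotopy category of wedges of suspensions of $\BP$, the resolution lifts functorially
to a cochain complex $W^{\bullet}(M)$ in that category. Short exact sequences in
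$\V$ split over $\BP_{*}$, so $W^{\bullet}$ takes them to termwise split sequences. Hence
$M\mapsto h(W^{\bullet}(M))$ is an exact functor to complexes of $E_{*}E$-comodules.

For an even finite spectrum $Y$, the complex $W^{\bullet}(\BP_{*}Y)$ is obtained by
splicing the cofiber sequences
$$
U^{\otimes k}\otimes Y\to\BP\otimes U^{\otimes k}\otimes Y\to U^{\otimes k+1}\otimes Y.
$$
All these spectra have only even cells. By \S\ref{shom}, $h(W^{\bullet}(\BP_{*}Y))$ is a
resolution of $h(Y)$.

Applying this to spheres and filtering $M$, we see that $h(W^{\bullet}(M))$ has
cohomology only in degree $0$ for every $M\in\V$. So
$M\mapsto H^{0}h(W^{\bullet}(M))$ is exact. It commutes with $\Sigma^{2}$, and takes
$\BP_{*}$ to $E_{*}$. Its values are therefore filtered by even shifts of $E_{*}$, and
by Proposition \ref{phartogs} it has the form $\Lambda T$.
\end{proof}

\begin{thm}\label{trec}
A model which detects $\alpha_{1}$ is standard.
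\end{thm}

\begin{proof}
Let $T$ be as in Proposition \ref{pfunctor}. The extension \eqref{eqalpha} does not split,
so Proposition \ref{palg} and Corollary \ref{cdescend} apply. We obtain an
autoequivalence $\bar T$ and a natural isomorphism
\begin{myeq}\label{eqbart}
h(W)\cong\bar T(E_{*}W)
\end{myeq}
for even finite spectra $W$. By \S\ref{slocal}(d), it extends to all evenly generated $W$.

We first show that $S\to R$ is an $E$-equivalence. By \eqref{eqbart}, the functor
$\bar T$ identifies $\Ext^{s,*}(E_{*}E)$ with $\Ext^{s,*}(h(E))$. This is $\pi_{*}E$ for
$s=0$, and it vanishes for $s>0$. The Adams spectral sequence for $G(E)$ now shows
that $x\mapsto G(x)$ is an isomorphism $\pi_{*}E\to\pi_{*}G(E)$. By \S\ref{shom}, this
says that $E\to E\otimes R$ is an equivalence.

It remains to show that $R$ is $E$-local. Let $\bar E$ be the cofiber of $S\to E$, and
set $W^{k}:=E\otimes\bar E^{\otimes k}$. This is a retract of $E^{\otimes k+1}$, so it is
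evenly generated. The cofiber sequences
\begin{myeq}\label{eqtower}
\bar E^{\otimes k}\to W^{k}\to\bar E^{\otimes k+1}\to\Sigma\bar E^{\otimes k}
\end{myeq}
splice to a resolution $E_{*}\to E_{*}W^{\bullet}$. By \eqref{eqbart},
$h(S)\to h(W^{\bullet})$ is also a resolution.

We claim that $h(\bar E^{\otimes k})\to h(W^{k})$ is injective for all $k$. This is clear
for $k=0$. If it holds up to $k$, then $h(\bar E^{\otimes k+1})$ is the cokernel of
$h(W^{k-1})\to h(W^{k})$, where $W^{-1}:=S$. This cokernel embeds in $h(W^{k+1})$, which
proves the claim.

Thus $G$ takes the last map of \eqref{eqtower} to a map which is zero on $E_{*}$. By
\S\ref{slocal}(c), $G$ kills $\Sigma^{-m}\bar E^{\otimes m}\to S$ for some $m$. If
$C_{m}$ is the cofiber of this map, then $X$ is a retract of $C_{m}\otimes X$, and so $R$
is a retract of $C_{m}\otimes R$. The latter is a finite extension of shifts of the
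$E$-modules $W^{k}\otimes R$. Hence $R$ is $E$-local.
\end{proof}

\begin{cor}
Theorem A(i) and Theorem B hold.
\end{cor}

\begin{proof}
The model detects $\alpha_{1}$, by Proposition \ref{ptwo} in the first case and by Lemma
\ref{ltrack} in the second.
\end{proof}

\section{The first $k$-invariant of a model}\label{ckinv}

At odd primes the Moore spectrum no longer sees $\alpha_{1}$. In its place we use the
first obstruction to realizing a comodule.

\begin{mysubsection}{The category of injectives}\label{sinj}
Let $\A$ be the category of countable $E_{*}E$-comodules concentrated in degrees
divisible by $q$. Since $E_{*}$ is countable and Noetherian, each of these has a
resolution by injective comodules lying in $\A$.

Given a model, let $\I$ be the spectrally enriched category whose objects are these
injectives $I$, and whose mapping spectra are the connective covers of the mapping
spectra from $\Phi\tilde I$ to $\Phi\tilde J$. We treat $\I$ as a ring spectrum with
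several objects. Its first two nonzero homotopy groups are
$$
A(I,J):=\pi_{0}\I(I,J)=\Hom(I,J),\qquad N(I,J):=\pi_{q}\I(I,J)=\Hom(\Sigma^{q}I,J).
$$
The ring $A$ and the bimodule $N$ do not depend on the model.

For a comodule $M$, let $M\sh$ be the left $A$-module $\Hom(M,-)$. The functor
$(-)\sh$ is exact, and turns injective resolutions in $\A$ into projective
resolutions. Thus
$$
\Ext^{s}_{A}(M\sh,M'{}\sh)=\Ext^{s}_{\A}(M',M)\qquad\text{and}\qquad
N\otimes_{A}M\sh=(\Sigma^{q}M)\sh
$$
for $M,M'\in\A$.
\end{mysubsection}

\begin{defn}\label{dtheta}
The $A$-bimodule $A\otimes_{\I}A$ has $\pi_{0}=A$ and $\pi_{q+1}=N$, with nothing in
between. Its first $k$-invariant
$$
\theta:A\to N[2p]
$$
is a map of modules over $A\otimes_{S}A\op$. We call it the \emph{first $k$-invariant
of the model}. For a left $A$-module $L$, we write $\theta(L):=\theta\otimes_{A}L$.
\end{defn}

\begin{remark}
Thus $\theta$ is a topological Hochschild cohomology class of degree $2p$. For $p=2$
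the section $P^{2}\I$ is a two-track category, and $\theta$ is the additive counterpart of
the class in $H^{4}$ which Blanc and Paoli assign to it in \cite{BlP}. For relations
between such classes and realizability, compare \cite{BKS,Sa}.
\end{remark}

\begin{mysubsection}{The realization obstruction}\label{skappa}
Let $M\to I^{\bullet}$ be an injective resolution in $\A$, and let $Z^{k+1}$ be the image
of $I^{k}\to I^{k+1}$. We choose triangles
$$
Y_{k}\to Y_{k-1}\xrightarrow{g_{k}}\Sigma^{1-k}\tilde I^{k}\qquad(1\leq k\leq q)
$$
in $\ho\Ln$, giving exact sequences
\begin{myeq}\label{eqyk}
0\to\Sigma^{-k}Z^{k+1}\to E_{*}Y_{k}\to M\to0,
\end{myeq}
as follows. Take $Y_{0}=\tilde I^{0}$, and let $g_{1}$ realize $I^{0}\to I^{1}$. For
$0<k<q$, the sequence \eqref{eqyk} splits uniquely for degree reasons. Let $g_{k+1}$
realize the projection onto $\Sigma^{-k}Z^{k+1}\subseteq\Sigma^{-k}I^{k+1}$.

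For $k=q$, the sequence \eqref{eqyk} defines a class
$$
\kappa(M)\in\Ext^{1}_{\A}(\Sigma^{q}M,Z^{q+1})=\Ext^{2p}_{\A}(\Sigma^{q}M,M).
$$
No model enters into this construction.
\end{mysubsection}

\begin{prop}\label{pkappa}
For every model, $\theta(M\sh)=\pm\kappa(M)$.
\end{prop}

\begin{proof}
For $Y\in\Ln$, let $Y^{\flat}$ be the left $\I$-module whose value at $J$ is the mapping
spectrum from $\Phi Y$ to $\Phi\tilde J$. Then
$\pi_{j}Y^{\flat}=(\Sigma^{j}E_{*}Y)\sh$. The connective cover of
$(\tilde I^{k})^{\flat}$ is the free module $F_{k}:=\I(I^{k},-)$.

Since $\Phi$ is triangulated, we have cofiber sequences
$(\tilde I^{k})^{\flat}[k-1]\to Y_{k-1}^{\flat}\to Y_{k}^{\flat}$. We lift them
inductively to cofiber sequences
$$
F_{k}[k-1]\to P_{k-1}\to P_{k},\qquad P_{0}=F_{0}.
$$
This is possible because the cofiber of $P_{k}\to Y_{k}^{\flat}$ has homotopy only in
degrees $\leq k-q$. In particular, for $P:=P_{q}$ the map $P\to Y_{q}^{\flat}$ is an
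isomorphism on homotopy in positive degrees. Thus $\pi_{0}P=M\sh$, and
$\pi_{j}P=0$ for $0<j<q$. Moreover, $\pi_{q}P=(\Sigma^{q}E_{*}Y_{q})\sh$ fits into the
extension
\begin{myeq}\label{eqpq}
0\to N\otimes_{A}M\sh\to\pi_{q}P\to(Z^{q+1})\sh\to0
\end{myeq}
which defines $\kappa(M)$. Here the first map is the action of $\pi_{q}\I$, and the second
is induced by the projection $P\to F_{q}[q]$.

Now $A\otimes_{\I}P$ is the complex $(I^{q})\sh\to\dotsb\to(I^{0})\sh$. The map
$A\otimes_{\I}P\to A\otimes_{\I}M\sh$ lies over $M\sh$, and its fiber is
$A\otimes_{\I}\tau_{\geq q}P$. Passing to fibers over $M\sh$ gives a fiber sequence
$$
A\otimes_{\I}\tau_{\geq q}P\to(Z^{q+1})\sh[q]\to\tau_{\geq q+1}(A\otimes_{\I}M\sh),
$$
whose homotopy sequence in degree $q$ is \eqref{eqpq}. So the induced map
$(Z^{q+1})\sh[q]\to N\otimes_{A}M\sh[q+1]$ classifies \eqref{eqpq}.

Finally, $\theta(M\sh)$ is the first $k$-invariant of $A\otimes_{\I}M\sh$. By
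naturality, it is the composite of this classifying map with the $k$-invariant of
$A\otimes_{\I}P$. The latter is the Yoneda class of the truncated resolution, so the
composite is $\pm\kappa(M)$.
\end{proof}

\begin{mysubsection}{Reduction modulo $p$}\label{smodp}
Let $\bar\A\subset\A$ consist of the comodules killed by $p$. Injective comodules are
$p$-divisible, so $A$ and $N$ are torsion-free. Set $\bar A:=A/p$ and $\bar N:=N/p$. Then
$\bar A(I,J)=\Hom({}_{p}I,{}_{p}J)$, and the comodules ${}_{p}I$ provide enough injectives
for $\bar\A$. Thus $(-)\sh$ also identifies $\Ext$ groups in $\bar\A$ with $\Ext$ groups
over $\bar A$.

The Postnikov decomposition of $\bar A\otimes_{A}\bar A$ is a cofiber sequence of
$\bar A$-bimodules
\begin{myeq}\label{eqe}
\bar A[1]\to\bar A\otimes_{A}\bar A\to\bar A\xrightarrow{\varepsilon}\bar A[2].
\end{myeq}
For an $\bar A$-module $L$, this gives a class
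$\varepsilon(L)\in\Ext^{2}_{\bar A}(L,L)$. For $\bar A$-modules $L$ and $L'$, it also
gives a homomorphism
$$
\partial:\Ext^{s}_{A}(L,L')=\Ext^{s}_{\bar A}(\bar A\otimes_{A}L,L')\to
\Ext^{s-1}_{\bar A}(L,L').
$$
Neither $\varepsilon$ nor $\partial$ depends on the model.
\end{mysubsection}

\begin{defn}\label{da}
The action of $\alpha_{1}$ on the model is recorded by the extension of $A$-bimodules
\begin{myeq}\label{eqb}
0\to N\to B\to A\to0,\qquad B:=\pi_{q}(\I\otimes C\alpha_{1}).
\end{myeq}
Let $a:\bar A\to\bar N[1]$ classify its reduction modulo $p$, and write
$a(L):=a\otimes_{\bar A}L$.
\end{defn}

\begin{lemma}\label{lunit}
Up to sign, $a((E_{*}/p)\sh)$ is the class of the reduction of \eqref{eqalpha} modulo $p$.
\end{lemma}

\begin{proof}
Let $P:=(L_{n}S)^{\flat}$, so that $\pi_{0}P=E_{*}\sh$. The action map
$B\otimes_{A}\pi_{0}P\to\pi_{q}(P\otimes C\alpha_{1})$ is an isomorphism of extensions
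of $\pi_{0}P$ by $\pi_{q}P$. The Spanier-Whitehead dual of $C\alpha_{1}$ is
$\Sigma^{-q}C\alpha_{1}$, so the target is $h(C\alpha_{1})\sh$. Now take kernels of $p$.
The functor $B\otimes_{A}(-)$ is exact, and ${}_{p}(M\sh)=(M/p)\sh$ for any $M$.
\end{proof}

The following formula is the link between the triangulation and the action of
$\alpha_{1}$:

\begin{prop}\label{pformula}
There is a unit $u\in\Fp^{\times}$ such that
$\partial\theta(L)=u\cdot a(L)\circ\varepsilon(L)^{p-1}$ for every $\bar A$-module $L$.
\end{prop}

The proof, which rests on B\"okstedt's calculations, is given in Appendix A.

\section{Rigidity at odd primes}\label{codd}

From now on $p$ is odd. To apply Proposition \ref{pformula}, we need comodules on which
$\varepsilon^{p-1}$ can be computed. We use the description of $\varepsilon$ as an
Eisenbud operator (cf.\ \cite{Ei}).

\begin{lemma}\label{leis}
Let $M\in\bar\A$ be finitely generated and free over $E_{*}/p$. Lift $M$ to a free
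$E_{*}$-module $\hat M$, and lift its coaction to an $E_{*}$-linear map
$\psi:\hat M\to E_{*}E\otimes_{E_{*}}\hat M$. Then $\pm\varepsilon(M\sh)$ is represented by
the cobar cocycle
$$
\tfrac1p\bigl((\Delta\otimes1)\psi-(1\otimes\psi)\psi\bigr)\pmod p.
$$
\end{lemma}

\begin{proof}
If $M\to I^{\bullet}$ is an injective resolution, then
$\bar A\otimes_{A}M\sh=({}_{p}I^{\bullet})\sh$. So $\varepsilon(M\sh)$ is the
$k$-invariant of the complex ${}_{p}I^{\bullet}$, whose cohomology is $M$ in degrees $0$
and $1$. We may replace $I^{\bullet}$ by any resolution by $p$-divisible comodules, since
these are acyclic for ${}_{p}(-)$.

Let $C^{k}:=(E_{*}E)^{\otimes k+1}\otimes_{E_{*}}\hat M\otimes\Q/\Z$. Define
$\delta:C^{k}\to C^{k+1}$ by the usual cobar formula, using $\psi$. Then
$\delta^{2}=p\omega$ and $\delta\omega=\omega\delta$, where up to sign $\omega$ applies the
displayed expression to the factor $\hat M$. Give $C^{k}\oplus C^{k-1}$ the differential
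$$
(x,y)\mapsto(\delta x-\omega y,\ px-\delta y).
$$
The cobar resolution ${}_{p}C^{\bullet}$ of $M$ embeds in the first summand, with
contractible quotient. So this is a $p$-divisible resolution of $M$. The kernel of $p$ on
it is a shift of the mapping cone of $\omega$ on ${}_{p}C^{\bullet}$, and the claim follows.
\end{proof}

\begin{defn}\label{dmj}
As usual, let $h_{j}$ and $b_{j-1}$ denote the classes in $\Ext^{*,*}(\BP_{*}/p)$ of the
cocycles
$$
t_{1}^{p^{j}}\qquad\text{and}\qquad
\tfrac1p\bigl(\Delta(t_{1}^{p^{j}})-t_{1}^{p^{j}}\otimes1-1\otimes t_{1}^{p^{j}}\bigr).
$$
For $j\geq1$, let $V_{j}$ be the extension defined by $h_{j}$. It is free over
$\BP_{*}/p$ on a primitive $x$ of degree $0$ and an element $y$ with coaction
$1\otimes y+t_{1}^{p^{j}}\otimes x$.

For a list $J=(j_{1},\dotsc,j_{p-1})$ of positive integers, let
$$
M_{J}:=V_{j_{1}}\otimes\dotsb\otimes V_{j_{p-1}}\qquad\text{and}\qquad
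b_{J}:=b_{j_{1}-1}\dotsb b_{j_{p-1}-1}.
$$
Let $\nu$ be the graded comodule endomorphism of $M_{J}$ which sends
$y\otimes\dotsb\otimes y$ to $x\otimes\dotsb\otimes x$, and all other basis elements to
zero. Writing $\End M_{J}$ for the comodule of $\BP_{*}$-linear endomorphisms, we set
$$
\chi_{J}:=h_{0}\,b_{J}\,\nu\in\Ext^{2p-1,*}(\End M_{J}).
$$
\end{defn}

\begin{prop}\label{pcrit}
If the image of $\chi_{J}$ in $\Ext^{2p-1,*}(\Lambda\End M_{J})$ is nonzero for some
$J$, then every model detects $\alpha_{1}$.
\end{prop}

\begin{proof}
Let $M:=\Lambda M_{J}$. Since $M$ is free over $E_{*}/p$, the cobar complex identifies
$\Ext^{s}_{\bar\A}(\Sigma^{t}M,M)$ with $\Ext^{s,t}(\Lambda\End M_{J})$.

Lift the coaction on each $V_{j}$ by the same formula, and use the product of these lifts
in Lemma \ref{leis}. This gives
$\pm\varepsilon(M\sh)=\sum_{r}b_{j_{r}-1}\nu_{r}$, where $\nu_{r}$ is the map
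$y\mapsto x$, $x\mapsto0$ on the $r$-th factor. The $\nu_{r}$ commute and square to zero,
so
$$
\varepsilon(M\sh)^{p-1}=(p-1)!\cdot b_{J}\,\nu.
$$
This class factors through the inclusion $E_{*}/p\to M$ of the bottom generator.

Now $a(L)$ is natural in $L$ on the derived category of $\bar A$. Hence Propositions
\ref{pkappa} and \ref{pformula} show that, for \emph{every} model,
$\partial\kappa(M)$ is a unit multiple of $a((E_{*}/p)\sh)\cdot b_{J}\,\nu$.

For the model $\Ln$ itself, $a((E_{*}/p)\sh)$ is a unit multiple of $h_{0}$ by Lemma
\ref{lunit}. So $\partial\kappa(M)\neq0$. Therefore $a((E_{*}/p)\sh)\neq0$ for every
model, and \eqref{eqalpha} never splits.
\end{proof}

Our first choice of $J$ is an algebraic version of the complexes built from
$\beta_{1}$ in \cite{Sc2}:

\begin{prop}\label{plinear}
If $n\geq2p$, the hypothesis of Proposition \ref{pcrit} holds for $J=(1,\dotsc,1)$.
\end{prop}

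\begin{proof}
Map $(\BP_{*},\Gamma)$ to the Hopf algebra $\Fp[t_{1}]/(t_{1}^{p})$, whose cohomology is
exterior on $h_{0}$ and polynomial on $b_{0}$. The comodule $V_{1}$ becomes trivial, so
$\chi_{J}$ has the nonzero image $h_{0}b_{0}^{p-1}\otimes\nu$. Thus $\chi_{J}\neq0$. Since
$2p-1\leq n-1$, Lemma \ref{lext} with $k=1$ shows that it remains nonzero over $E_{*}E$.
\end{proof}

To reach heights of order $\sqrt p$ we use many different $V_{j}$, and detect $\chi_{J}$
in the cohomology of the Morava stabilizer algebra
$$
S(r)=\Fp[t_{1},t_{2},\dotsc]/(t_{i}^{p^{r}}-t_{i}).
$$
This Hopf algebra is obtained from $\Gamma$ by base change along the map
$\BP_{*}\to\Fp$ with $v_{r}\mapsto1$ and $v_{i}\mapsto0$ for $i\neq r$.

\begin{prop}\label{pcascade}
If $m\geq3$ and $4m-2\leq p$, then
$h_{0}\prod_{i=1}^{m-1}h_{2i}\,b_{2i-1}^{2i}$ is nonzero in $H^{*}(S(2m))$.
\end{prop}

This is proved in Appendix B.

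\begin{prop}\label{psqrt}
Suppose that $m\geq3$, that $4m-2\leq p$, and that $m(m-1)\geq p-1$. Then the hypothesis
of Proposition \ref{pcrit} holds for every $n\geq2m$.
\end{prop}

\begin{proof}
Choose integers $0\leq k_{i}\leq2i$, for $1\leq i\leq m-1$, with sum $p-1$. Let $J$ contain
$k_{i}$ copies of $2i$. By \S\ref{sloc}, the map from $\Ext$ over $\Gamma$ to $\Ext$ over
$E(2m)_{*}E(2m)$ factors through $\Ext$ over $E_{*}E$. So it suffices to show that
$\chi_{J}$ is nonzero over $S(2m)$. We keep the same names for the comodules after base
change.

Fix $i$, and write $k=k_{i}$ and $t=t_{1}^{p^{2i}}$. The coaction on
$\End(V_{2i}^{\otimes k})$ is $\exp(t\otimes d)$, where $d$ is a sum of $2k$ commuting
operators of square zero. Let $\ell$ be the functional on this comodule given by the trace
pairing with $\nu_{1}\dotsb\nu_{k}$. It is nonzero, and $\ell d=0$. Choose $w$ with
$\ell(w)=1$. Since $d^{2k+1}=0$ and $2k+1\leq4m-3<p$, the expression
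$$
z_{i}:=\sum_{s=1}^{2k+1}\frac{t^{s}}{s!}\otimes d^{s-1}w
$$
is a well-defined $1$-cocycle, and $\ell$ takes it to $t$.

The external product of the $z_{i}$ is a class in $H^{m-1}(S(2m);\End M_{J})$. Its trace
pairing with $\chi_{J}$ is $\pm h_{0}\prod_{i}h_{2i}b_{2i-1}^{k_{i}}$. This divides the
class of Proposition \ref{pcascade}, so it is nonzero. Hence so is $\chi_{J}$.
\end{proof}

\begin{proof}[Proof of Theorem A]
Case (i) was proved in Section \ref{crec}, and the statement about track categories
follows from Lemma \ref{ltrack}. For odd $p$, by Theorem \ref{trec}, we need only verify
the hypothesis of Proposition \ref{pcrit}. In case (ii) this is Proposition \ref{plinear}.

In case (iii), let $m$ be the least positive integer with $m(m-1)\geq p-1$. Then
$(m-1)(m-2)<p-1$, so $2m<2\sqrt p+3\leq n$. For $p\geq29$ we have
$4m-2<4\sqrt p+4<p$. For $p=19$ and $p=23$ we have $m=5$ and $m=6$ respectively, and
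again $4m-2\leq p$. So Proposition \ref{psqrt} applies.
\end{proof}

\section*{Appendix A: \ The $k$-invariant modulo $p$}

Here we derive the formula used in Section \ref{codd}. We write $\Z$ for $\Z_{(p)}$, and
$K^{e}:=K\otimes_{S}K\op$ for a ring spectrum $K$. Set
$$
D:=\Z\otimes_{\Z^{e}}\Fp^{e}\simeq\Fp\otimes_{\Z}\Fp\qquad\text{and}\qquad
\Theta:=\Z\otimes_{\Z^{e}}\Fp=\THH(\Z;\Fp).
$$
Then $\Theta$ is a commutative $D$-algebra, and $\Theta\otimes_{D}\Fp=\THH(\Fp)$. We need two
results of B\"okstedt \cite{Bok} (see also \cite{AR}). First, $\pi_{*}\THH(\Fp)$ is
concentrated in even degrees. Second, $\pi_{*}\Theta$ is exterior on a class $\lambda$ of
degree $2p-1$ and polynomial on a class of degree $2p$.

\begin{propa}[\ref{pformula}]
There is a unit $u\in\Fp^{\times}$ such that
$\partial\theta(L)=u\cdot a(L)\circ\varepsilon(L)^{p-1}$ for every $\bar A$-module $L$.
\end{propa}

\begin{proof}
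Let $\bar\theta:A\to\bar N[2p]$ be the reduction of $\theta$. It is adjoint to a map of
$\bar A$-bimodules $\bar A\otimes_{A}\bar A\to\bar N[2p]$. Let $\partial\theta$ be the
restriction of this map to $\bar A[1]$. Then
$\partial\theta(L)=\partial\theta\otimes_{\bar A}L$. So it suffices to show that
$\partial\theta=u\cdot a\circ\varepsilon^{p-1}$ as maps of $\bar A$-bimodules.

\smallskip
\noindent\textbf{Step I.}\ The bimodule $A$ has a compatible action of the
$\Z^{e}$-algebra $\Z$, and $\bar N$ has one of $\Fp$. Hence the mapping spectrum
$Q:=\map_{A^{e}}(A,\bar N)$ is a $\Theta$-module. It has no homotopy in positive degrees,
and $\bar\theta\in\pi_{-2p}Q$.

Since $\bar A^{e}=A^{e}\otimes_{\Z^{e}}\Fp^{e}$, each $D$-module $K$ gives an
$\bar A$-bimodule $A\otimes_{\Z}K$, and
$$
\map_{\bar A^{e}}(A\otimes_{\Z}K,\bar N)\simeq\map_{D}(K,Q).
$$
The functor $A\otimes_{\Z}(-)$ takes the Postnikov decomposition
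$$
\Fp[1]\to D\to\Fp\xrightarrow{\varepsilon}\Fp[2]
$$
to \eqref{eqe}. This decomposition also shows that
$\Ext^{*}_{D}(\Fp,\Fp)=\Fp[\varepsilon]$. Under the equivalence above,
$\partial\theta$ corresponds to the composite
$$
\Fp[1]\to D\to\tau_{\leq2p}\Theta\xrightarrow{\ \cdot\bar\theta\ }Q[2p].
$$

\noindent\textbf{Step II.}\ Let $\Theta'$ be the fiber of $\tau_{\leq2p}\Theta\to\Fp$. Its
homotopy is $\Fp$ in degrees $2p-1$ and $2p$. Its $k$-invariant as a $D$-module is a
multiple of $\varepsilon$, and is detected by the action of $\pi_{1}D$. That action is zero,
because $\pi_{1}\Theta=0$. Thus $\Theta'\simeq\Fp[2p-1]\oplus\Fp[2p]$.

The map $D\to\tau_{\leq2p}\Theta$ induces a map $f:\Fp[1]\to\Theta'$ on fibers over $\Fp$.
For degree reasons $f=(c\,\varepsilon^{p-1},0)$, with $c\in\Fp$. The $k$-invariant
$\Fp\to\Theta'[1]$ is $f\circ\varepsilon$. If $c$ were zero, $\Fp[2p-1]$ would therefore be
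a summand of $\tau_{\leq2p}\Theta$. We would then have
$\pi_{2p-1}(\Theta\otimes_{D}\Fp)\neq0$, which contradicts the evenness of $\THH(\Fp)$. So
$c\neq0$.

It follows that $\partial\theta=c\cdot a'\circ\varepsilon^{p-1}$, where
$a':\bar A\to\bar N[1]$ is a bimodule map whose restriction to $A$ is
$\lambda\cdot\bar\theta\in\pi_{-1}Q$.

\smallskip
\noindent\textbf{Step III.}\ It remains to show that $a'$ is a unit multiple of $a$. Let
$H:=\map_{\I^{e}}(\I,\bar N)$. Restriction along $\I\to A\to\bar A$ is injective on
homotopy classes of bimodule maps into $\bar N[1]$. Indeed, in all three cases these are
derivations into $\bar N$ modulo inner derivations, as $\pi_{1}\I=0$. So we need only
compute the image of $\lambda\cdot\bar\theta$ in $\pi_{-1}H$.

The map $\I\to A$ extends to a map of $\Z$-algebras $A':=\I\otimes\Z\to A$. Restriction
along it is a $\Theta$-linear map
$$
Q\to\map_{A'{}^{e}}(A',\bar N)\simeq\map_{\Z^{e}}(\Z,H)\simeq\map_{\Fp}(\Theta,H).
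$$
If $\theta'$ is the image of $\bar\theta$, the element we want is $\theta'(\lambda)$.

Let $F$ be the fiber of $\Z^{e}\to\Z$. Since $A'\otimes_{\I}A'=\I\otimes\Z^{e}$, the map
$A'\otimes_{\I}A'\to A\otimes_{\I}A$ induces a map on the fibers of the two
multiplications, and hence a map
$$
\phi:\I\otimes F\to N[q+1]\to\bar N[q+1].
$$
By Definition \ref{dtheta}, $\theta'$ is the composite of the boundary
$\I\otimes\Z\to\I\otimes F[1]$ with $\phi[1]$. The boundary map is an isomorphism
$\pi_{2p-1}\Theta\to\pi_{q}(F\otimes_{\Z^{e}}\Fp)=\pi_{q}F$. Thus, up to a unit,
$\theta'(\lambda)$ is the composite of $\phi$ with the map $\I[q]\to\I\otimes F$ given by a
generator of $\pi_{q}F\cong\Z/p$.

The section $x\mapsto x\otimes1$ identifies the fiber of $A\otimes_{\I}A\to A$ with
$A\otimes_{\I}(A/\I)$, where $A/\I$ is the cofiber of $\I\to A$. Likewise
$F\simeq\Z\otimes(\Z/S)$. A generator of $\pi_{q}F$ comes from the map $S^{q}\to\Z/S$ induced
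by $C\alpha_{1}\to\Z$. By naturality, our composite is therefore the reduction modulo $p$ of
$$
\I[q]=(\I\otimes C\alpha_{1})/\I\to A/\I\to N[q+1].
$$
The first map has the same fiber as $\I\otimes C\alpha_{1}\to A$, and $\pi_{q}$ of this fiber
is $B$. So the composite classifies the extension \eqref{eqb}, as required.
\end{proof}

\section*{Appendix B: \ A product in the cohomology of the Morava stabilizer algebra}

The algebra $S(r)$ is graded modulo $2(p^{r}-1)$, with $t_{k}$ in degree $2(p^{k}-1)$.
For $r<p-1$ we use the following facts from \cite[4.3.15 and Theorems 6.3.1--6.3.5]{Ra1}.

\begin{enumerate}
\renewcommand{\labelenumi}{(\alph{enumi})}
\item The formula for $\Delta(t_{r+1}^{p^{j}})$ shows that $\pm b_{j-1}$ is represented by
the cocycle
$$
\sum_{k=1}^{r}t_{k}^{p^{j}}\otimes t_{r+1-k}^{p^{j+k}}.
$$
\item $S(r)$ has an exhaustive increasing Hopf algebra filtration, in which
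$t_{k}^{p^{j}}$ has filtration $k$ for $k\leq r$. The associated graded $E^{0}S(r)$ is a
truncated polynomial algebra on the classes of the $t_{k}^{p^{j}}$, for $k\geq1$ and
$j\in\Z/r$. Its Lie algebra has a direct factor $L(r,r)$, dual to the generators with
$k\leq r$.
\item Let $\Omega$ be the Chevalley-Eilenberg complex of $L(r,r)$, which is the exterior
algebra on these $r^{2}$ generators. In each cohomological and internal degree,
$H^{*}(E^{0}S(r))$ is a subquotient of $\Omega$.
\end{enumerate}
By (b), there is a multiplicative chain map from the cobar complex of $E^{0}S(r)$ to
$\Omega$. It projects each tensor factor to the indecomposables, and kills the generators
with $k>r$.

The product below is modeled on Kostant's cascade of orthogonal roots (see \cite{Ko}).

\begin{propa}[\ref{pcascade}]
If $m\geq3$ and $4m-2\leq p$, then
$\gamma:=h_{0}\prod_{i=1}^{m-1}h_{2i}\,b_{2i-1}^{2i}$ is nonzero in $H^{*}(S(2m))$.
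\end{propa}

\begin{proof}
Let $r=2m$. Since $p$ is odd, we have $2r-2\leq p-1$, and so $r<p-1$. The class $\gamma$ has
cohomological degree $s:=r(r-1)/2$.

For $j,l\in\Z/r$, let $x_{j,l}\in\Omega$ be the generator corresponding to
$t_{k}^{p^{j}}$, where $1\leq k\leq r$ and $k\equiv l-j$. It has internal degree
$2(p^{l}-p^{j})$. Represent $\gamma$ by the product $g$ of the cocycles $t_{1}^{p^{2i}}$
and those in (a). The leading term of $g$ maps to
$$
\bar g:=\pm\prod_{i=0}^{m-1}x_{2i,2i+1}
\Bigl(\sum_{c\in\Z/r}x_{2i,c}\,x_{c,2i+1}\Bigr)^{2i}\in\Omega^{s}.
$$

\noindent\textbf{Step I.}\ Order $\Z/r$ by
$$
2m-2\prec\dotsb\prec2\prec0\prec1\prec3\prec\dotsb\prec2m-1,
$$
and set $x_{j,l}=0$ unless $j\prec l$. The elements strictly between $2i$ and $2i+1$ are
$0,1,\dotsc,2i-1$. So the $i$-th factor of $\bar g$ becomes
$$
(2i)!\cdot x_{2i,2i+1}\prod_{c=0}^{2i-1}x_{2i,c}\,x_{c,2i+1}.
$$
Each $x_{j,l}$ with $j\prec l$ occurs in exactly one of these factors, and $2i<p$. Thus the
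monomial $\mu:=\prod_{j\prec l}x_{j,l}$ occurs in $\bar g$ with nonzero coefficient.

\smallskip
\noindent\textbf{Step II.}\ We claim that every monomial $\mu'\in\Omega$ of the same
internal degree as $\mu$ is divisible by $\mu$.

Give $x_{j,l}$ the weight $e_{l}-e_{j}\in\Z^{r}$. The weight of any monomial has
coordinates of absolute value at most $r-1$, with sum zero. Let $(w_{0},\dotsc,w_{r-1})$ be
the difference of the weights of $\mu$ and $\mu'$. Then $|w_{j}|\leq2r-2\leq p-1$, and
$\sum_{j}w_{j}p^{j}$ is divisible by $p^{r}-1$. This sum can equal $\pm(p^{r}-1)$ only if
the $w_{j}$ are all $p-1$ or all $1-p$, which is impossible since $\sum_{j}w_{j}=0$. So it is
zero. Reducing repeatedly modulo $p$, we find that all $w_{j}$ vanish.

Thus $\mu$ and $\mu'$ have the same weight. Consider the linear form on $\Z^{r}$ which
sends $e_{j}$ to the position of $j$ in the order $\prec$. It is positive on the weight of
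$x_{j,l}$ exactly when $j\prec l$. So it attains its maximum over all monomials at $\mu$, and
any other monomial attaining this maximum is divisible by $\mu$. This proves the claim.

\smallskip
\noindent\textbf{Step III.}\ We work in the internal degree of $\gamma$. By Step II,
$\Omega^{s-1}=0$. So $\bar g$ is not a coboundary, and neither is the leading term of $g$.
Moreover $H^{s-1}(E^{0}S(r))=0$, by (c).

Suppose that $g=dy$, with $y$ of least possible filtration. If this exceeded the
filtration of $g$, the leading term of $y$ would be a cocycle, hence a coboundary, and we
could lower the filtration of $y$. So $y$ has the same filtration as $g$. But then the
leading term of $g$ is a coboundary, which is a contradiction.
\end{proof}

\end{document}
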